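\documentclass{elsarticle}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newenvironment{example}{\paragraph{Example}}{\hfill \qed \\}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\tO}{\tilde{O}}

\begin{document}

\begin{frontmatter}

\title{Breaking the $1/\tau$ Barrier for Range Majority Queries\\ in Almost Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\tau$-majority of a range of an array $A[1,n]$ is an element that fills more than a fraction $\tau$ of the range. Known structures of almost linear size test $\Theta(1/\tau)$ candidates even to decide whether a $\tau$-majority exists, and a reduction from set intersection suggested that this is unavoidable. We show that it can be avoided when $1/\tau$ is polynomial in $n$. For every $\epsilon>0$ there is a $\delta>0$ and a structure of $O(n^{1+\epsilon})$ words that decides the question with $O(n^\epsilon+(1/\tau)/n^\delta)$ cell probes. Analogous bounds hold for range modes, set disjointness and entries of $(\max,+)$ products. They become RAM times if the matrix multiplication exponent is $2$. For inner products we obtain RAM times unconditionally: $m$ integer vectors of any dimension $d$ can be preprocessed deterministically in $O(m^{1+\epsilon}d)$ time so that the inner product of any two is found in $O(m^\epsilon+d/m^\delta)$ time. For $d$ a small power of $m$, all earlier polynomial savings over scanning needed space close to $m^2$.
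\end{abstract}

\end{frontmatter}

\section{Introduction}

Frequency queries on array ranges ask which elements are common in a given part $A[i,j]$ of an array $A[1,n]$. Finding the most frequent one, the {\em mode}, has resisted fast solutions in small space. This has drawn attention to a variant whose cost depends on a frequency threshold.

\begin{definition}
For $0<\tau<1$, a {\em $\tau$-majority} of $A[i,j]$ is an element with more than $\tau(j-i+1)$ occurrences in it. A {\em reporting query} lists one position in $[i,j]$ for each $\tau$-majority. A {\em decision query} tells whether there is any.
\end{definition}

The space needed for these queries is well understood. Navarro and Thankachan \cite{NT16} showed that $\Theta(n\log(1/\tau))$ bits are necessary and sufficient for reporting. They asked whether time $O(1/\tau)$ is possible in that space, and whether weaker queries, such as decision, are cheaper. Gawrychowski and Nicholson \cite{GN17} reached time $O(1/\tau)$ and proved that decision needs as much space as reporting.

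The query cost is much less understood. Time $O(1/\tau)$ is called optimal because there can be about $1/\tau$ answers, but the known structures spend it even when there are none. Belazzougui et al.~\cite{BGMNN21} raised the question of an output-sensitive cost. Gawrychowski and Nicholson gave evidence against it, by a reduction from set intersection. The underlying obstacle is shared by many problems: to compare two out of $m$ stored objects of size $d\ll m$, it seemed that one must either read the objects or use space close to $m^2$.

In this paper we show that almost linear space is enough to read polynomially less than the objects. For range queries we obtain the following result, in Section~\ref{sec:ranges}. Space is measured in words of $w=\Omega(\log n)$ bits, and a {\em probe} is the reading of one word.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a $\delta>0$ such that any array $A[1,n]$ can be stored in $O(n^{1+\epsilon})$ words supporting the following queries, with $\tau$ given at query time.
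\begin{enumerate}
\item Decide whether a range has a $\tau$-majority, and find one if so, with $O(n^\epsilon+(1/\tau)/n^\delta)$ probes.
\item Report its $occ$ $\tau$-majorities with $O((1+occ)n^\epsilon+(1/\tau)/n^\delta)$ probes.
\item Find a mode of a range having $\sigma$ distinct elements with $O(n^\epsilon+\sigma/n^\delta)$ probes.
\end{enumerate}
\end{theorem}

Thus, if $1/\tau$ is any fixed power of $n$, however small, decision takes $(1/\tau)^{1-\Omega(1)}$ probes in $O(n^{1+\epsilon})$ space. All our queries are deterministic and exact, and all bounds are worst-case.

We introduce the technique in Section~\ref{sec:ip} on inner products. There we also bound the query and construction times on the word RAM.

\begin{theorem}\label{thm:ip}
For every $\epsilon>0$ there is a $\delta>0$ such that any vectors $a_1,\ldots,a_m$, $a'_1,\ldots,a'_m\in\mathbb{Z}^d$, with entries of $O(w)$ bits and $w=\Omega(\log(md))$, can be preprocessed deterministically in $O(m^{1+\epsilon}d)$ time and space so that any $\langle a_i,a'_j\rangle$ is computed in $O(m^\epsilon+d/m^\delta)$ time.
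\end{theorem}

Majorities require comparing large counts, which one inner product cannot do. In Section~\ref{sec:batch} we show how to retrieve many short inner products at once, and in Section~\ref{sec:sums} we use them to perform the comparisons.

\begin{theorem}\label{thm:sums}
For every $\epsilon>0$ there is a $\delta>0$ such that any integer vectors $x_1,\ldots,x_m,y_1,\ldots,y_m\in[0,M]^d$, with $d,M\le m^{O(1)}$ and $w=\Omega(\log m)$, can be stored in $O(m^{1+\epsilon}d)$ words supporting these queries: given $i$, $j$ and an integer $\theta$, list the coordinates $c$ with $x_i[c]+y_j[c]=\theta$, or those with $x_i[c]+y_j[c]\ge\theta$. The listing may be stopped at any point, and costs $O((1+occ)m^\epsilon+d/m^\delta)$ probes if $occ$ coordinates are listed.
\end{theorem}

Theorems~\ref{thm:main} and \ref{thm:sums} count probes, not computation. The only steps of their queries that take more than $\polylog$ time per probe are products of square matrices over a fixed field of characteristic 2. Hence the same bounds are RAM times if the matrix multiplication exponent $\omega$ in that characteristic is 2. The current bound $\omega\le 9/4$ \cite{OAI26,ABZ26} does not suffice. Table~\ref{tab:results} collects the results.

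\begin{table}[t]
\begin{center}
\small
\begin{tabular}{l|c|c|c}
Query & Previous & New & Measure\\
\hline
Range $\tau$-majority decision & $1/\tau$ & $n^\epsilon+(1/\tau)/n^\delta$ & probes\\
Range mode, $\sigma$ symbols & $\sigma$ & $n^\epsilon+\sigma/n^\delta$ & probes\\
Range frequency moments, $\sigma$ symbols & $\sigma$ & $n^\epsilon+\sigma/n^\delta$ & time\\
Disjointness, $m$ sets of size $d$ & $d$ & $m^\epsilon+d/m^\delta$ & probes\\
Inner product, $m$ vectors of length $d$ & $d$ & $m^\epsilon+d/m^\delta$ & time\\
\end{tabular}
\end{center}
\caption{Query costs in almost linear space, ignoring polylogarithmic factors, when $1/\tau$, $\sigma$ and $d$ are small powers of the input size.}
\label{tab:results}
\end{table}

\section{Related Work}

We review range frequency queries and set intersection, and then state the tools we need. We write $\lg$ for $\log_2$ and $[r]$ for $\{1,\ldots,r\}$. The notation $\tO$ hides factors polylogarithmic in $m$, which we assume larger than a constant depending on $\epsilon$.

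\subsection{Range Majorities and Modes}

After the first structure for range $\tau$-majorities, by Karpinski and Nekrich \cite{KN08}, Durocher et al.~\cite{DHMNS13} obtained time $O(1/\tau)$. Belazzougui et al.~\cite{BGMNN21} achieved that time in linear space with $\tau$ given at query time. These structures, like the encodings \cite{NT16,GN17}, produce a list of candidates and verify them one by one. For range modes, the classical tradeoff is about $n^2/T^2$ space for time $T\le\sqrt{n}$ \cite{KMS05,CDLMW14}. On an alphabet of size $\sigma$ one can instead count every symbol.

\subsection{Set Intersection and Thin Products}

For sets of total size $N$, disjointness queries take time $T\le\sqrt N$ in space $O(N^2/T^2)$ \cite{CP10}, which was conjectured to be optimal \cite{GKLP17}. Goldstein et al.~\cite{GLP19} derived from that conjecture that $m$ sets over a universe of size $u$ need space $m^{2-o(1)}$ or time $u^{1/2-o(1)}$.

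Alman and Vassilevska Williams \cite{AV26} recently broke this bound, in the work closest to ours. For $d\le m^{1/18}$ they answer inner product queries in time $O(d^{0.437})$ after $O(m^2/d^{0.063})$ preprocessing, and they reach any positive power of $d$ with a smaller saving over $m^2$. Majdoddin \cite{Maj26} enlarged the range of $d$. Karingula and Lovett \cite{KL26} gave a simpler algorithm for $K$ inner products known in advance. Its main bound is at least $m\sqrt K$, so it improves on $Kd$ only for $K>m^2/d^2$. Theorem~\ref{thm:ip} saves less per query than \cite{AV26}, but it lowers the preprocessing from nearly quadratic to almost linear. In particular, it improves polynomially on $Kd$ as soon as $K\ge m^{1+2\epsilon}$ and $d\ge m^{2\epsilon}$.

We take from \cite{AV26,KL26}, and ultimately from Sch\"onhage \cite{Sch81}, the plan of writing an inner product as a sum of products shared by many queries, minus a short private correction. Our identity is a different one. It combines decoding along lines \cite{BF90}, exponent vectors on a sphere \cite{Beh46,DGY11}, and the concentration of the degree of a monomial (as used, e.g., in \cite{CLP17}). Confining unwanted terms to a small subspace is known as interference alignment, and is used to obtain high download rates in private information retrieval \cite{SJ16,FIKW22}.

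\subsection{Tools}\label{sec:tools}

We use four standard facts.

{\em Hoeffding's bound} \cite{Hoe63}. A sum of $N$ independent variables, each confined to an interval of length $R$, is at least $t$ above its mean with probability at most $\exp(-2t^2/(NR^2))$. The same holds below the mean.

{\em Greedy codes.} Any set $W\subseteq\Sigma^k$ contains at least $|W|/(2^k|\Sigma|^t)$ words that pairwise differ in more than $t$ positions. To find them, repeatedly choose a word and discard those within distance $t$.

{\em Yates' algorithm} \cite{Yat37}. A Kronecker product of $k$ matrices of constant size, none with more rows than columns, can be applied to a vector of length $N$ with $O(kN)$ operations.

{\em Behrend's sets} \cite{Beh46}. There is a subset of $[N]$ of size $N^{1-o(1)}$ in which $s_1+s_2=2s$ implies $s_1=s_2=s$.

We also need a way to combine many weak tests into a strong one. Consider Laurent polynomials, that is, polynomials whose exponents may be negative, and give each variable an integer {\em weight}. The weight $\wt(\alpha)$ of a monomial $x^\alpha$ is the weighted sum of its exponents. We write $P\preceq t$ if all monomials of $P$ have weight at most $t$. For an integer $\mu\ge1$, define the multilinear polynomial
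\[
\Phi(y_1,\ldots,y_\ell)=\sum_{T\subseteq[\ell],\,|T|<\mu}\ \prod_{g\in T}(1-y_g)\prod_{g\notin T}y_g .
\]

\begin{lemma}\label{lem:vote}
Let $y_1,\ldots,y_\ell$ be Laurent polynomials with $y_g-\beta_g\preceq-1$, where $\beta_g\in\{0,1\}$. If every $\beta_g$ is 1, then $\Phi-1\preceq-\mu$. If at least $2\mu$ of them are 0, then $\Phi\preceq-\mu$.
\end{lemma}
\begin{proof}
All factors $y_g$ and $1-y_g$ are $\preceq 0$. The sum over all subsets $T$ equals 1, so $1-\Phi$ is the sum over $|T|\ge\mu$. In the first case, each of these terms has at least $\mu$ factors $1-y_g\preceq-1$. In the second case, each term of $\Phi$ has more than $\mu$ factors $y_g\preceq-1$.
\end{proof}

\section{An $O(m^{1+\epsilon}d)$ Words Structure for Inner Products}\label{sec:ip}

This section proves Theorem~\ref{thm:ip}. Fix an integer $b\ge8$, to be chosen according to $\epsilon$, and the constants $r=(4b^3)^b$ and $q=2b^3r$. Let $k$ be the least multiple of $r$ with $r^{(b-6)k}\ge m$, and put
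\[
X=\{0,\ldots,q-1\}^k,\qquad \PP=\{0,\ldots,2q-1\}^{bk},\qquad \Delta=\exp\frac{k}{2b^2r^2q^2}.
\]
Then $|X|\le r^{2k}=m^{O(1/b)}$ and $|\PP|\le r^{(b+1)k}=m^{1+O(1/b)}$, with absolute constants in the exponents. Moreover, $\Delta$ is at least a positive power of $m$ that depends only on $b$. We use $X$ both as a set of points and as a set of exponent vectors.

\subsection{The Basic Idea}

We want to store $m$ polynomials in one table, indexed by $X\times\PP$, so that each of them can be read along {\em every} translate of its own set of addresses. Any two polynomials can then be read at the same addresses, where their product can be precomputed. What we read is not exact, but the error lies in a small fixed subspace.

\begin{lemma}\label{lem:int}
There are sets $\Omega,J\subseteq X$, with $|\Omega|\ge|X|/2$, $|J|\le|X|/\Delta$ and $J$ downward closed, and maps $\phi_1,\ldots,\phi_m:X\to\{0,\ldots,q-1\}^{bk}$, with the following property. For any integer polynomials $u_1,\ldots,u_m$ with exponents in $\Omega$, there is an integer polynomial $f(x,p)$ such that, for all $i\in[m]$ and $a\in\mathbb{Z}^{bk}$,
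\[
f(x,\phi_i(x)+a)-u_i(x)
\]
agrees on $X$ with a polynomial whose exponents are in $J$.
\end{lemma}

We prove the lemma in Section~\ref{sec:align}, and first show how it is used. Call {\em noise} any function on $X$ given by a polynomial with exponents in $J$.

Noise is determined by its values at the points of $J$. Indeed, as $J$ is downward closed, the noise functions are spanned by the Newton polynomials $\prod_l\binom{x_l}{\beta_l}$ for $\beta\in J$, and the Newton coefficient at $\beta$ depends only on the values at points $x\le\beta$, which lie in $J$. So we can pad the known values with zeros, convert to the Newton basis, erase the coefficients outside $J$, and convert back. Let $E$ be the $X\times J$ matrix of this map. Both conversions are Kronecker powers of unitriangular integer matrices. Thus $E$ is integral, and both $E$ and its transpose can be applied in $\tO(|X|)$ time.

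Cut the input vectors into {\em chunks} of $|\Omega|^2$ coordinates, padding with zeros, and consider one chunk. Write its part of $a_i$ in the $\Omega\times\Omega$ cells of an otherwise zero $X\times X$ matrix $A_i$. Write its part of $a'_j$ in transposed order in a matrix $A'_j$. The chunk contributes $\tr(A_iA'_j)$ to the answer.

Let $Y$ be the $X\times X$ matrix $Y[x,\alpha]=x^\alpha$. It is a Kronecker power of a fixed Vandermonde matrix, so $Y'=\kappa Y^{-1}$ is integral for some positive integer $\kappa=m^{O(1)}$. Define
\[
U_i=YA_iY',\qquad V_j=YA'_jY',\qquad\text{so that}\qquad \tr(U_iV_j)=\kappa^2\tr(A_iA'_j).
\]
Every column of $U_i$ or $V_j$ lists the values of an integer polynomial with exponents in $\Omega$. For each $x'\in X$, let $f_{x'}$ be the polynomial that Lemma~\ref{lem:int} gives for the columns $x'$ of $U_1,\ldots,U_m$. For each $x\in X$, let $g_x$ be the one it gives for the columns $x$ of $V_1,\ldots,V_m$.

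For a query $(i,j)$, let $p(x,x')=\phi_i(x)+\phi_j(x')\in\PP$, and define the matrices
\[
F[x,x']=f_{x'}(x,p(x,x')),\qquad G[x',x]=g_x(x',p(x,x')).
\]
By the lemma, all the columns of $F-U_i$ and $G-V_j$ are noise. Therefore $F=U_i+ER$ and $G=V_j+ES$, where $R$ and $S$ consist of the rows in $J$ of $F-U_i$ and $G-V_j$. Expanding $\tr(FG)$ gives
\begin{equation}\label{eq:trace}
\tr(U_iV_j)=\tr(FG)-\tr(R\,(V_jE))-\tr(S\,(U_iE))-\tr((RE)(SE)).
\end{equation}

For each chunk we store the values of all $f_{x'}$ and $g_x$ on $X\times\PP$, and all the matrices $U_i$, $V_j$, $U_iE$ and $V_jE$. Then $R$ and $S$ are obtained with $O(|J||X|)$ lookups, and $RE$ and $SE$ with $2|J|$ applications of the transpose of $E$. The last three terms of (\ref{eq:trace}) thus cost $\tO(|X|^2/\Delta)$ time per chunk.

The first term is handled for all chunks together. We store the single table
\[
H(x,x',p)=\sum_{\text{chunks}}f_{x'}(x,p)\,g_x(x',p),\qquad (x,x',p)\in X\times X\times\PP .
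\]
The sum of $\tr(FG)$ over the chunks equals $\sum_{x,x'}H(x,x',p(x,x'))$. There are at most $1+4d/|X|^2$ chunks, so a query takes $\tO(|X|^2+d/\Delta)$ time. The space is $m^{1+O(1/b)}d$.

\subsection{Aligning the Noise}\label{sec:align}

We now prove Lemma~\ref{lem:int}. Let $\mu=k/b$. Name the $k$ variables $x_{t,c}$, for $t\in[k/r]$ and $c\in[r]$, and give $x_{t,c}$ the weight $c$.

\paragraph{Addresses}
Consider words $s$ of $k$ symbols from $\Sigma=[r]^b$, with the positions cut into $k/r$ blocks of length $r$. Let $t(g)$ be the block of position $g$. Call $s$ {\em balanced} if, for each block and each $l\in[b]$, the components $s_{g,l}$ in the block form a permutation of $[r]$. There are $(r!)^{bk/r}\ge(r/e)^{bk}$ balanced words. A squared norm $\|s_g\|^2$ takes at most $br^2$ values. We keep the balanced words having the most common sequence of norms, and extract from them a greedy code with distances above $3\mu$. Its size is at least
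\[
\frac{(r/e)^{bk}}{(br^2)^k\,2^k\,r^{3k}}\ \ge\ r^{(b-6)k}\ \ge\ m,
\]
because $r\ge2be^b$. Give each $i\in[m]$ its own codeword $s$, and define
\[
\phi_i(x)_{g,l}=x_{t(g),s_{g,l}},\qquad
y_{i,g}(x,p)=\prod_{l=1}^b\left(\frac{p_{g,l}}{x_{t(g),s_{g,l}}}\right)^{s_{g,l}} .
\]
As $s$ is balanced, each variable appears exactly $b$ times in $\phi_i(x)$.

The monomial $y_{i,g}$ tests the symbol at position $g$. Substitute $p=\phi_{i'}(x)+a$, where $i'$ has codeword $s'$. If $s'_g=s_g$, then $y_{i,g}-1\preceq-1$. Otherwise, all monomials of $y_{i,g}$ have weight at most $\langle s_g,s'_g\rangle-\|s_g\|^2$. This integer is negative, since $s_g$ and $s'_g$ are distinct and have equal norm. So $y_{i,g}\preceq-1$.

\begin{example}
Take $b=r=2$ for illustration, and $s_g=(1,2)$, so $y=(p_1/x_1)(p_2/x_2)^2$. For the same symbol we get $y=(1+a_1/x_1)(1+a_2/x_2)^2$, which is 1 plus terms of negative weight. For $s'_g=(2,1)$ we get $y=(x_2+a_1)(x_1+a_2)^2/(x_1x_2^2)$. Its heaviest monomial is $x_1/x_2$, of weight $-1$.
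\end{example}

\paragraph{Exponents}
Let $W$ be the mean of $\wt(\alpha)$ over $\alpha\in X$. Call a variable {\em short} in $\alpha$ if its exponent is less than $br$. Let $\Omega$ contain the $\alpha\in X$ with $\wt(\alpha)\le W+\mu/2$ and at most $k/b^2$ short variables. Let $J=\{\beta\in X:\wt(\beta)\le W-\mu/2\}$, which is downward closed.

By Hoeffding's bound, each of the two deviations of the weight by $\mu/2$ has probability at most $\exp(-\mu^2/(2kr^2q^2))=1/\Delta$. The mean number of short variables is $kbr/q=k/(2b^2)$, so it exceeds $k/b^2$ with probability at most $\exp(-k/(2b^4))$. The bounds on $|J|$ and $|\Omega|$ follow.

\paragraph{The polynomial}
Call position $g$ {\em active} for $(i,\alpha)$ if no variable in the denominator of $y_{i,g}$ is short in $\alpha$. For $\alpha\in\Omega$, at most $b\cdot k/b^2=\mu$ positions are inactive. Writing $u_i[\alpha]$ for the coefficients of $u_i$, set
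\begin{equation}\label{eq:f}
f(x,p)=\sum_{i=1}^m\sum_{\alpha\in\Omega}u_i[\alpha]\;x^\alpha\;\Phi\big(y_{i,g}(x,p):g\text{ active for }(i,\alpha)\big).
\end{equation}
Since $\Phi$ is multilinear, the denominators contain only variables that are not short, each with exponent at most $br$. They are cancelled by $x^\alpha$, so $f$ is a polynomial.

Now substitute $p=\phi_{i'}(x)+a$. For $i=i'$, Lemma~\ref{lem:vote} gives $\Phi-1\preceq-\mu$. For $i\ne i'$, the codewords differ in more than $2\mu$ active positions, so $\Phi\preceq-\mu$. Hence
\[
f(x,\phi_{i'}(x)+a)-u_{i'}(x)\ \preceq\ W-\mu/2 .
\]
On $\{0,\ldots,q-1\}$, a power with exponent $q$ or more equals a combination of lower powers. As the weights are positive, this rewriting does not increase them, and it leaves all the exponents in $J$. This proves Lemma~\ref{lem:int}.

\subsection{Construction}

The code is found by enumerating $\Sigma^k$, in $\tO(r^{bk}2^kr^{3k})=m^{1+O(1/b)}$ time. The matrices of a chunk take $\tO(m|X|^3)$ time. Each of its $2|X|$ polynomials (\ref{eq:f}) is expanded into monomials in $\tO(m|X|4^k)$ time. The exponents of $x$ are below $q$ and those of $p$ are at most $r<2q$. So the coefficients fit in a table indexed by $X\times\PP$, and Yates' algorithm turns it into the table of values in $\tO(|X||\PP|)$ time. The table $H$ is then formed directly. All numbers have $O(w+k+\log d)=O(w)$ bits.

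The total time is $m^{1+O(1/b)}d$. Taking $b$ large enough concludes the proof of Theorem~\ref{thm:ip}.

\section{Retrieving Many Short Inner Products}\label{sec:batch}

Testing $g$ pairs of numbers for an equality takes inner products of length about $g^2$. To gain anything, an inner product of length $u$ must therefore cost less than $\sqrt u$, which is far beyond Theorem~\ref{thm:ip}. We reach this cost in an amortized sense.

\begin{lemma}\label{lem:batch}
For every $\eta>0$ there is a $\gamma\in(0,\eta]$ such that any vectors $a_{i,c},a'_{j,c}\in\F_2^u$, for $i,j\in[m]$, $c\in[d]$ and $u\le m^\gamma$, can be stored in $O(m^{1+\eta}d)$ words so that, given $i$ and $j$, all the $d$ values $\langle a_{i,c},a'_{j,c}\rangle$ are obtained with $O(m^\eta+d\,m^{\gamma/9})$ probes.
\end{lemma}

The difficulty is that a table like $H$ is read at many places for each inner product. We give a version of Lemma~\ref{lem:int} that superimposes several tables, and apply it twice: once to form the products, and once to merge those readings.

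\subsection{Superimposing Several Tables}

The parameters of Section~\ref{sec:ip} are now redefined. Let $b\ge16$, $h\ge1$ and $a\ge bh$ be powers of two, and let $k$ be a multiple of $b$. Put
\[
q=(8bha)^b,\quad \mu=k/b,\quad Z=(\F_q^*)^{hk},\quad \PP=(\F_q^a)^k,\quad \Delta=\exp\frac{k}{2b^2hq^2}.
\]
Note that $|Z|\le|\PP|^{1/b}$. The variables are $z_{g,c}$, for $g\in[k]$ and $c\in[h]$, and coefficients lie in any field $\F\supseteq\F_q$. Let $I$ be the set of exponent vectors with entries of absolute value at most $q/2-1$. Then $|I|=|Z|$, and a Laurent polynomial with exponents in $I$ is determined by its values on $Z$.

A {\em type} is a vector $t\in\{0,1\}^h$, and we write $z_g^t=\prod_cz_{g,c}^{t_c}$. If a word $v^t\in\PP$ is chosen for every type, their joint address $p(z)\in\PP$ is given by
\begin{equation}\label{eq:address}
p(z)_g=\sum_t z_g^t\,v^t_g .
\end{equation}

\begin{lemma}\label{lem:types}
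There are a code $\CC\subseteq\PP$ with $|\CC|\ge|\PP|^{1-5/b}$, a set $\Omega=-\Omega\subseteq I$ with $|\Omega|\ge(1-2^{h+2}/\Delta)|Z|$, and for each type a set $J_t\subseteq I\setminus\Omega$ with $|J_t|\le|Z|/\Delta$, with the following property. For each type $t$ there is a linear map from families $(u_v)_{v\in\CC}$ of Laurent polynomials with exponents in $\Omega$ to tables $f:Z\times\PP\to\F$ such that, for any choice of codewords in (\ref{eq:address}),
\[
f(z,p(z))-u_{v^t}(z)
\]
agrees on $Z$ with a Laurent polynomial whose exponents are in $J_t$. If $h=1$, then $J_0=-J_1$.
\end{lemma}
\begin{proof}
Fix $S\subseteq\F_q$ of size $q/(8bha)=q^{1-1/b}$, and let $D=a|S|=q/(8bh)$. Let $\CC\subseteq(S^a)^k$ be a greedy code with distances above $3\mu$. Its size is at least $|S|^{ak(1-3/b)}/2^k\ge q^{ak(1-5/b)}$. For $s\in S^a$, let $L_s$ be the Lagrange polynomial that is 1 at $s$ and 0 on the rest of $S^a$. Its total degree is at most $D$.

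For type $t$, let $\wt_t$ give $z_{g,c}$ the weight $2t_c-1$. Then $z_g^{t'}/z_g^t$ has negative weight for every $t'\ne t$. So $p(z)_g/z_g^t$ is $v^t_g$ plus terms of negative weight, and
\begin{equation}\label{eq:test}
L_s\big(p(z)_g/z_g^t\big)-L_s(v^t_g)\preceq-1 .
\end{equation}
This Laurent polynomial involves only the variables $z_{g,c}$ of position $g$, with exponents in $[-D,D]$.

Call $g$ {\em active} for $\alpha\in I$ if $|\alpha_{g,c}|\le q/2-1-D$ for all $c$. Let $\Omega$ contain the $\alpha\in I$ that have at most $\mu$ inactive positions and satisfy $|\wt_t(\alpha)|<\mu/2$ for all $t$. Let $J_t=\{\alpha\in I:\wt_t(\alpha)\le-\mu/2\}$. For a uniform $\alpha$, each weight has mean 0, and each of the $2^{h+1}$ tails has probability at most $\exp(-\mu^2/(2hkq^2))=1/\Delta$. A position is inactive with probability at most $2hD/(q-1)\le1/(2b)$. So more than $\mu$ are inactive with probability at most $\exp(-k/(2b^2))\le1/\Delta$. This gives the stated sizes.

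Finally, for type $t$ define
\[
f(z,p)=\sum_{v\in\CC}\sum_{\alpha\in\Omega}u_v[\alpha]\;z^\alpha\;\Phi\big(L_{v_g}(p_g/z_g^t):g\text{ active for }\alpha\big),
\]
and substitute $p=p(z)$. All exponents stay in $I$, because $\Phi$ is multilinear and only active positions are used. Any $v\ne v^t$ differs from $v^t$ in more than $2\mu$ active positions. By (\ref{eq:test}) and Lemma~\ref{lem:vote}, we have $\Phi-1\preceq-\mu$ for $v=v^t$, and $\Phi\preceq-\mu$ otherwise. Since $\wt_t(\alpha)<\mu/2$, the exponents of $f(z,p(z))-u_{v^t}(z)$ lie in $J_t$.
\end{proof}

\begin{example}
For $h=1$, one position of the address is $p=v^0+zv^1$. Type 0 looks at $p$, and sees $v^0$ disturbed by a positive power of $z$. Type 1 looks at $p/z$, and sees $v^1$ disturbed by a negative power.
\end{example}

\subsection{Merging the Readings}

From now on $Z$, $\PP$, $\Omega$ and $\Delta$ refer to the case $h=1$. For $v,v'\in\PP$, the {\em line sum} of a table $H:Z\times\PP\to\F$ is
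\[
\sum_{z\in Z}H\big(z,\,(v'_g+z_gv_g)_{g\in[k]}\big).
\]
It has $|Z|$ terms, many more than $\Delta$. We show that, when many tables are summed along the same $(v,v')$, each costs only a small power of $\Delta$.

\begin{lemma}\label{lem:lines}
For every $b$, and every $a$ large enough in terms of $b$, there is a finite field $\F\supseteq\F_q$ such that the following holds for all $k$, with some $B\le|\PP|^{O(1/b)}$. Any $N\ge B$ tables can be stored in $N|\PP|^{1+O(1/b)}$ field elements so that, given $v$ and $v'$, their $N$ line sums are computed with $O(kN\Delta^{1/10})$ operations.
\end{lemma}
\begin{proof}
We first treat a single position, that is, tables on $\F_q^*\times\F_q^a$. We use a second instance of Lemma~\ref{lem:types}, marked with hats, with the same $b$. Let $\hat h$ be the least power of two not below $\lg q$, let $\hat a=b\hat h$, and let $\hat k$ be the least multiple of $b$ with $\hat q^{\,\hat a\hat k(1-5/b)}\ge q^a$. Let $\F$ contain $\F_q$ and $\F_{\hat q}$.

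Keep $b$ fixed and let $a$ grow. Then $q$ and $2^{\hat h}\le q^2$ are polynomial in $a$, while $\hat h$, $\hat a$ and $\hat q$ are polylogarithmic in $a$. Thus $\hat k\ge a/\polylog a$, and $\hat\Delta\ge\exp(a/\polylog a)$ exceeds every polynomial in $a$. For $a$ large enough,
\begin{equation}\label{eq:ratio}
|\hat Z|/|\hat\Omega|\le\exp\frac{1}{20b^2q^2}=\Delta^{1/(10k)},\qquad
|\hat\PP|\le q^{a/(1-5/b)}\,\hat q^{\,\hat ab}=q^{a(1+O(1/b))}.
\end{equation}

Assign a distinct type $t(z)\in\{0,1\}^{\hat h}$ to each $z\in\F_q^*$, and a distinct codeword $\pi(p)\in\hat\CC$ to each $p\in\F_q^a$. Take $|\hat\Omega|$ tables $H_\alpha$, indexed by $\alpha\in\hat\Omega$. For each $z$, encode with type $t(z)$ the family with coefficients $u_{\pi(p)}[\alpha]=H_\alpha(z,p)$, using zero for the remaining codewords. Store the {\em sum} of the resulting $q-1$ tables on $\hat Z\times\hat\PP$.

Given $\ell=(v,v')$, choose the codeword $\pi(v'+zv)$ for type $t(z)$, and any codeword for the unused types. Read the $|\hat Z|$ cells at the addresses (\ref{eq:address}) and interpolate. No set $\hat J_t$ meets $\hat\Omega$, so the coefficient at $\alpha\in\hat\Omega$ is exactly $\sum_zH_\alpha(z,v'+zv)$. In matrix form,
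\[
\mathrm{Dec}\cdot\mathrm{Sel}_\ell\cdot\mathrm{Enc}=\mathrm{Sum}_\ell ,
\]
where $\mathrm{Sel}_\ell$ selects $|\hat Z|$ cells, and $\mathrm{Enc}$ and $\mathrm{Dec}$ do not depend on $\ell$.

For $k$ positions, with $\ell_g=(v_g,v'_g)$, we take Kronecker products:
\[
\mathrm{Dec}^{\otimes k}\cdot\Big(\bigotimes_g\mathrm{Sel}_{\ell_g}\Big)\cdot\mathrm{Enc}^{\otimes k}=\bigotimes_g\mathrm{Sum}_{\ell_g}.
\]
The right side maps $B=|\hat\Omega|^k$ tables on $Z\times\PP$ to their line sums. We store their image under $\mathrm{Enc}^{\otimes k}$. By (\ref{eq:ratio}) and $|\hat Z|\le|\hat\PP|^{1/b}$, this image has $|\PP|^{1+O(1/b)}$ cells, and $B\le|\PP|^{O(1/b)}$. A query reads $|\hat Z|^k\le B\Delta^{1/10}$ cells and applies $\mathrm{Dec}^{\otimes k}$ with Yates' algorithm. For $N$ tables we use $\lceil N/B\rceil$ copies.
\end{proof}

\subsection{From Line Sums to Inner Products}

We now prove Lemma~\ref{lem:batch}. Fix $b$ and $a$ as in Lemma~\ref{lem:lines}, and let $k$ be the least multiple of $b$ with $|\PP|^{1-5/b}\ge m$. Then $|\PP|=m^{1+O(1/b)}$, $|\Omega|\ge|Z|/2$, and $m^\gamma\le\Delta=O(m^\gamma)$ for a constant $0<\gamma\le1/b$. Give each $i\in[m]$ a codeword $v(i)\in\CC$. Let $\nu=3B|Z|=m^{O(1/b)}$.

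\paragraph{Matrix products}
Suppose that we have $\nu\times\nu u$ matrices $U_i$ and $\nu u\times\nu$ matrices $V_j$, with $u\le\Delta$, and want to retrieve $U_iV_j$. Cut the inner dimension into $O(\nu u/|Z|)$ chunks, each indexed by $\Omega$. In a chunk, form a polynomial whose coefficient at $z^\alpha$ is column $\alpha$ of $U_i$, and one whose coefficient at $z^{-\alpha}$ is row $\alpha$ of $V_j$. Apply Lemma~\ref{lem:types} entry by entry, with type 1 to the first family and type 0 to the second. This gives a table $f$ of column vectors and a table $f'$ of row vectors.

For a query $(i,j)$, let $p(z)_g=v(j)_g+z_gv(i)_g$, $F(z)=f(z,p(z))$ and $G(z)=f'(z,p(z))$. The exponents of $F$ lie in $\Omega\cup J_1$, those of $G$ lie in $\Omega\cup(-J_1)$, and the coefficients in $\Omega$ are the original ones. In characteristic 2, for $|e|<q-1$, the sum of $z^e$ over $z\in\F_q^*$ is 1 if $e=0$ and 0 otherwise. Therefore $\sum_zF(z)G(z)=\sum_\alpha F[\alpha]G[-\alpha]$, and adding over the chunks,
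\begin{equation}\label{eq:product}
U_iV_j=\sum_{z\in Z}\Big(\sum_{\text{chunks}}ff'\Big)(z,p(z))\ -\sum_{\text{chunks}}\ \sum_{\alpha\in J_1}F[\alpha]\,G[-\alpha].
\end{equation}

The first term consists of $\nu^2$ line sums. The entries of $F[\alpha]=\sum_zz^{-\alpha}f(z,p(z))$ are line sums too, and so are those of $G[-\alpha]$. The second term has $O(\nu u|J_1|/|Z|)=O(\nu)$ summands. Altogether we need the line sums of $O(\nu^2)$ tables that do not depend on the query. By Lemma~\ref{lem:lines}, they take $m^{1+O(1/b)}$ words and $\tO(\nu^2\Delta^{1/10})$ time. It remains to evaluate the second term, a product of a $\nu\times O(\nu)$ matrix and an $O(\nu)\times\nu$ matrix, which needs no further probes.

\paragraph{Independent inner products}
We use the construction of Ruzsa and Szemer\'edi \cite{RS78}. Let $Q\subseteq[\nu/3]$ be a Behrend set, and identify $\nu^{2-o(1)}$ of the indices $c$ with the pairs $(x,s)\in[\nu/3]\times Q$. View $U_i$ and $V_j$ as $\nu\times\nu$ arrays of vectors of length $u$, set
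\[
U_i[x,x+s]=a_{i,(x,s)},\qquad V_j[x+s,x+2s]=a'_{j,(x,s)},
\]
and leave the other cells zero. A nonzero contribution to entry $(x,x+2s)$ of $U_iV_j$ requires $s_1+s_2=2s$ with $s_1,s_2\in Q$. So that entry is $\langle a_{i,(x,s)},a'_{j,(x,s)}\rangle$.

Repeating this until all $d$ indices are covered takes $m^{1+O(1/b)}d$ words and $m^{O(1/b)}+d\,m^{\gamma/10+o(1)}$ probes. Lemma~\ref{lem:batch} follows by taking $b$ large enough. If $\omega=2$, the product in (\ref{eq:product}) takes $O(\nu^2\Delta^{1/10})$ time, and the bound of the lemma also holds for RAM time.

\section{Searching for Equal and Large Sums}\label{sec:sums}

We derive Theorem~\ref{thm:sums} from Lemma~\ref{lem:batch}, with $\eta=\epsilon/2$. We use two standard reductions: hashing modulo primes, and replacing an inequality by equalities between prefixes (see, e.g., \cite{VW13}).

\paragraph{Equal sums}
We may assume $0\le\theta\le2M$. Cut the coordinates into {\em groups} of at most $g=\lceil m^{\gamma/3}\rceil$. It suffices to identify the groups that contain an answer, since we can then scan them at cost $O(g)$ each.

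For a prime $R$ and a set $T\subseteq[g]$, consider the parity of the number of coordinates $c\in T$ of a group with
\begin{equation}\label{eq:cong}
x_i[c]+y_j[c]\equiv\theta\pmod R .
\end{equation}
This is an inner product over $\F_2$ of length $gR$. The first vector has 1s at $(c,\,x_i[c]\bmod R)$ for $c\in T$, and the second at $(c,\,(\theta-y_j[c])\bmod R)$. They depend on $\theta$ only through $\theta\bmod R$.

Choose $O(\log m)$ primes at random among the first $2g\lceil\lg2M\rceil$, and $O(\log m)$ uniformly random sets $T$. If a group has no answer, its nonzero differences $x_i[c]+y_j[c]-\theta$ have at most $g\lg2M$ prime factors in total. So, with probability at least $1/2$, a chosen prime makes (\ref{eq:cong}) fail on the whole group. On the other hand, if (\ref{eq:cong}) holds somewhere in a group, a chosen $T$ gives odd parity with probability $1/2$. There are only $m^{O(1)}$ combinations of $i$, $j$, $\theta$, a group and a prime. Hence one fixed choice ensures, for all queries, that a group has an answer if and only if, for every chosen prime, some chosen set gives odd parity.

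The primes are $O(g\log^2m)$, so $gR\le m^\gamma$. For each chosen $R$, each chosen $T$ and each residue of $\theta$, we build the structure of Lemma~\ref{lem:batch} on the $\lceil d/g\rceil$ groups. The space is $\tO(g\,m^{1+\eta}d)=O(m^{1+\epsilon}d)$. A query uses $O(\log^2m)$ of these structures, which costs
\[
\tO\big(m^\eta+\lceil d/g\rceil\,m^{\gamma/9}\big)=O(m^\epsilon+d/m^{\gamma/5})
\]
probes.

\paragraph{Large sums}
Let $0\le x,y\le M$ and $1\le\theta\le2M$, the other thresholds being trivial. Put $D_\ell=\lfloor x/2^\ell\rfloor+\lfloor y/2^\ell\rfloor+\lfloor-\theta/2^\ell\rfloor$. Then $D_0=x+y-\theta$, $D_\ell=-1$ once $2^\ell>2M$, and
\[
2D_{\ell+1}\le D_\ell\le2D_{\ell+1}+3 .
\]
If some $D_\ell\ge0$, then $D_0\ge0$. If $D_0\ge0$, then the last nonnegative $D_\ell$ is at most 1. Thus $x+y\ge\theta$ if and only if $D_\ell\in\{0,1\}$ for some $\ell$. A query for large sums is therefore the union of $O(\log m)$ queries for equal sums on truncated vectors, each listing only true answers. Adjusting $\epsilon$ and $\delta$ absorbs the logarithm, and concludes the proof of Theorem~\ref{thm:sums}.

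\begin{corollary}
For every $\epsilon>0$ there is a $\delta>0$ such that $m$ sets of size at most $d\le m^{O(1)}$, over any universe, can be stored in $O(m^{1+\epsilon}d)$ words so that the disjointness of any two is decided with $O(m^\epsilon+d/m^\delta)$ probes.
\end{corollary}
\begin{proof}
Rename the elements to $[M-1]$, with $M=md+1$. A random partition of them into $d$ buckets shows that we can have $O(\log m)$ elements of each set in each bucket. Create a coordinate for each bucket and each pair of ranks $(l,l')$ up to this bound. In it, $x_i$ holds the $l$th element of set $i$ in the bucket, and $y_j$ holds $M$ minus the $l'$th element of set $j$ in the bucket. Either entry is 0 if its element does not exist. The sets intersect if and only if one of these $O(d\log^2m)$ coordinates has sum $M$.
\end{proof}

\section{Range Majorities, Modes and Moments}\label{sec:ranges}

We now prove Theorem~\ref{thm:main}, assuming $\epsilon\le1$. For a range of length $L$, let $\theta=\lfloor\tau L\rfloor+1$. We seek the elements with at least $\theta$ occurrences, and $1\le L/\theta\le\min(1/\tau,n)$. We store $A$ and the sorted list of positions of each element. Then any one element can be counted and located in a range with $O(\log n)$ probes.

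Let $\eta=\epsilon/3$, let $\delta_0\le1$ be the constant of Theorem~\ref{thm:sums} for $\eta$, and let $\delta_1=\eta\delta_0$. We build one structure for each pair of powers of two $\lambda,t\le2n$. It serves the queries with $\lambda/2<L\le\lambda$ and $t/2<L/\theta\le t$.

\paragraph{Structure}
As in earlier work \cite{DHMNS13,NT16}, cover $A$ with {\em pieces} of length $2\lambda$ that start every $\lambda$ positions, truncated at the end of $A$. Each query served lies inside a piece. The {\em candidates} of a piece are the elements with more than $\lambda/(2t)$ occurrences in it. There are at most $d=4t$ of them, and they include all the answers because $\theta\ge L/t>\lambda/(2t)$. The candidate lists take $O(n)$ words.

Let $s=\lceil t/n^{\delta_1}\rceil$. For each piece and each multiple $p$ of $s$ in it, let $C_p[c]$ be the number of occurrences of its $c$th candidate in $A[1,p]$, or 0 if there is no such candidate. We put the vectors $x_p=n-C_p$ and $y_p=C_p$ of all the pieces in one structure of Theorem~\ref{thm:sums}, padded to $m=\lceil2n/s+n^\eta\rceil$ vectors of each kind. We have $n^\eta\le m=O(n)$ and $md=O(n^{1+\eta})$. Over all $\lambda$ and $t$, the space is $O(n^{1+2\eta}\log^2n)=O(n^{1+\epsilon})$.

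\paragraph{Majorities}
If $L\le2s$, we scan the range. Otherwise, let $p$ and $p'$ be the first and last multiples of $s$ in $[i,j]$. We check individually the at most $2s$ elements of $A[i,p]$ and $A[p'+1,j]$. Any other answer occurs at least $\theta$ times in $A[p+1,p']$. So it is a candidate $c$, of the piece containing the range, with
\[
x_p[c]+y_{p'}[c]\ge n+\theta .
\]
Conversely, every such candidate is an answer. We list them with Theorem~\ref{thm:sums} and drop those already found. For a decision query we stop at the first. The total number of probes is
\[
O\big(s\log n+(1+occ)\,n^\eta+t/n^{\delta_1}\big),
\]
which proves the first two parts with $\delta=\delta_1/2$.

\paragraph{Modes}
Let $\varphi\ge L/\sigma$ be the frequency of a mode. We try the thresholds $\lceil L/2\rceil,\lceil L/4\rceil,\ldots$ until a decision query succeeds, and then binary search upwards for $\varphi$. All thresholds tried are at least $\varphi/2$. Thus we make $O(\log n)$ decision queries with $L/\theta\le2\sigma$, and the one with $\theta=\varphi$ returns a mode. This concludes the proof of Theorem~\ref{thm:main}.

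\medskip
For statistics that are polynomials in the frequencies, Theorem~\ref{thm:ip} applies directly and gives unconditional RAM times. The $e$th {\em frequency moment} of a range is the sum of the $e$th powers of the frequencies of its elements.

\begin{corollary}
For every $\epsilon>0$ there is a $\delta>0$ such that, for any constant integer $e\ge1$, an array $A[1,n]$ with $\sigma$ distinct elements can be preprocessed in $O(n^{1+\epsilon})$ time and space so that the exact $e$th frequency moment of any range is computed in $O(n^\epsilon+\sigma/n^\delta)$ time.
\end{corollary}
\begin{proof}
Proceed as above with $\delta_0$ taken from Theorem~\ref{thm:ip}, a single piece, $t=\sigma$, and all the elements as candidates. By the binomial theorem, $\sum_c(C_{p'}[c]-C_p[c])^e$ is an inner product of length $(e+1)\sigma$ between a vector that depends on $p$ and one that depends on $p'$. We then correct the terms of the at most $2s$ distinct elements in $A[i,p]$ and $A[p'+1,j]$, in $O(\log n)$ time each.
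\end{proof}

\section{Conclusions}

We have shown that, in almost linear space, the $\Theta(1/\tau)$ candidates of a range majority query need not be inspected one by one. When $1/\tau$ is polynomial in $n$, polynomially fewer probes decide whether any of them qualifies. In particular, no cell-probe lower bound of $(1/\tau)^{1-o(1)}$ holds in this regime for $n^{1+\epsilon}$ space. The same technique applies to modes, set disjointness and inner products, and for inner products it gives both almost linear construction time and sublinear query time.

The constants $\delta$ we obtain are tiny, and our structures are not practical. We leave three questions open. The first is whether the bounds of Theorem~\ref{thm:main} hold for RAM time without assuming $\omega=2$; the only obstacle is the last product in (\ref{eq:product}). The second is whether the saving survives in linear space, or in the $O(n\log(1/\tau))$ bits of an optimal encoding. The third concerns subpolynomial values of $1/\tau$, where the additive term $n^\epsilon$ makes our bounds useless. This includes the polylogarithmic universes of the set intersection conjecture of P\u{a}tra\c{s}cu and Roditty \cite{PR14}, on which our results have no bearing.

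\end{document}
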